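\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}} \newcommand{\QQ}{\mathbb{Q}} \newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}} \newcommand{\KK}{\mathbb{K}} \newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cF}{\mathcal{F}} \newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}} \newcommand{\cO}{\mathcal{O}} \newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sD}{\mathsf{D}} \newcommand{\sF}{\mathsf{F}} \newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}} \newcommand{\sL}{\mathsf{L}} \newcommand{\sr}{\mathsf{r}}
\newcommand{\sw}{\mathsf{w}} \newcommand{\GS}{\mathfrak{G}}
\newcommand{\cl}{\operatorname{cl}} \newcommand{\ch}{\operatorname{ch}}
\newcommand{\Coh}{\operatorname{Coh}} \newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}} \newcommand{\wt}{\operatorname{wt}}
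\newcommand{\DT}{\mathrm{DT}} \newcommand{\WIT}{\mathrm{WIT}} \newcommand{\fix}{\mathrm{fix}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dbl}[1]{\Bigl\langle\!\!\Bigl\langle #1 \Bigr\rangle\!\!\Bigr\rangle}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\title[Counting curves on elliptic threefolds]
{Counting curves on elliptic Calabi--Yau threefolds:\\
Jacobi forms and the Huang--Katz--Klemm conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Huang, Katz and Klemm for elliptic Calabi--Yau
threefolds with a section and integral fibres: over every curve class of the
base, the all-genus Gromov--Witten partition function is a meromorphic Jacobi
form with the predicted weight, index and denominator. The elliptic
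transformation law was known for reduced classes by work of Oberdieck and Shen.
We obtain it for all classes by passing through Donaldson--Thomas invariants of
higher rank, with one step for each term of a Farey sequence. The modular
transformation law comes from a Feynman graph sum on an auxiliary Fano fibration.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that curve counts on a Calabi--Yau variety have
automorphic generating series. In dimension one these are counts of branched
covers of an elliptic curve. Their quasimodularity goes back to Dijkgraaf
(\cite{Dij}), Kaneko--Zagier (\cite{KZ}) and Eskin--Okounkov (\cite{EO}), and
Goujard and M\"oller (\cite{GM}) derived it from sums over Feynman graphs. The
central case of the prediction is that of compact threefolds (\cite{BCOV}). For
threefolds fibred in elliptic curves, Huang, Katz and Klemm (\cite{HKK})
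conjectured a very strong form of it: the counts in all genera assemble into
Jacobi forms, whose elliptic variable is the genus parameter.

In this paper we prove their conjecture. Throughout, $X$ is a smooth complex
projective threefold with $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$, and
$\pi:X\to B$ is a flat morphism to a smooth surface, with integral fibres of
arithmetic genus one and a section~$\sigma$. The standard example is the
resolved hypersurface of degree $18$ in $\PP(1,1,1,6,9)$, with $B=\PP^2$. For a
curve class $k$ on $B$ we put
\[
\ell=-K_B,\qquad W=\sigma+\tfrac12\ell,\qquad m(k)=\tfrac12\,k\cdot(k-\ell).
\]
The Gromov--Witten invariants $\mathrm{GW}_{g,\beta}$ of $X$ define the series
\[
F_{g,k}(q)=\sum_{\pi_*\beta=k}\mathrm{GW}_{g,\beta}\,q^{W\cdot\beta},\qquad
\sum_k Z_k\,v^k=\exp\Bigl(\sum_{k\neq0}\sum_{g\geq0}F_{g,k}\,u^{2g-2}v^k\Bigr).
\]
Let $\eta$ be the Dedekind function and let
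\[
\phi_{-2,1}(q,p)=(p-2+p^{-1})\prod_{j\geq1}\frac{(1-pq^j)^2(1-p^{-1}q^j)^2}{(1-q^j)^4}
\]
be the weak Jacobi form of weight $-2$ and index $1$ (\cite{EZ}). We fix finitely
many nef divisors $J_l$ on $B$ whose sum $J$ is ample, and set
\[
k_l=J_l\cdot k,\qquad
\Theta_k=\prod_l\prod_{s=1}^{k_l}\phi_{-2,1}(q,p^s),\qquad
\bar m(k)=m(k)+\sum_l\sum_{s=1}^{k_l}s^2 .
\]

\begin{Thm}\label{thm:main}
For every effective class $k$ there is a weak Jacobi form $\varphi_k$ of weight
$6\,\ell\cdot k-2\sum_lk_l$ and index $\bar m(k)$ such that
\[
Z_k=\frac{\varphi_k(q,p)}{\eta(q)^{12\,\ell\cdot k}\;\Theta_k(q,p)},\qquad p=e^{iu}.
\]
\end{Thm}

Thus $Z_k$ is a meromorphic Jacobi form of weight $0$ and index $m(k)$, with the
character of $\eta^{12\ell\cdot k}$ and with poles only at torsion points. Weak
Jacobi forms of given weight and index form a finite-dimensional space. So
finitely many numbers determine $Z_k$ in all genera and all fibre degrees.

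\medskip
A Jacobi form obeys two transformation laws. The elliptic law is best stated for
the Donaldson--Thomas invariants $\DT_{n,\beta}$, the Behrend-weighted Euler
characteristics of the Hilbert schemes of curves. Let
$\DT_k=\sum_{\pi_*\beta=k}\sum_n\DT_{n,\beta}\,q^{W\cdot\beta}(-p)^n$. By the
comparison of ideal sheaves with stable pairs (\cite{Br}) and of stable pairs
with stable maps (\cite{Pa}), the $q$-coefficients of $\DT_k/\DT_0$ are rational
functions of $p$, and
\begin{equation}\label{eq:mnop}
Z_k=\DT_k/\DT_0\qquad\text{under } p=e^{iu}.
\end{equation}

\begin{Thm}\label{thm:ell}
For every effective class $k$ the $q$-coefficients of $\Psi=\Theta_k\,\DT_k/\DT_0$
are Laurent polynomials in $p$, and
$\Psi(q,pq)=q^{-\bar m(k)}p^{-2\bar m(k)}\,\Psi(q,p)$.
\end{Thm}

Oberdieck and Shen (\cite{OS}) proved the elliptic law for reduced $k$, that is,
when every effective summand of $k$ is primitive. On $\PP^2$ this covers the
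class of a line only. For other classes $Z_k$ has poles at torsion points
$p^r=q^b$ with $r>1$, and one has to cross them to get from $p$ to $pq$. Our main
observation is that the expansion of $Z_k$ next to such a pole counts sheaves of
rank~$r$ (Corollary~\ref{cor:rank}).

The modular law is a statement about each genus. Let $\partial=12\,\partial/\partial E_2$
act on the ring $\QQ[E_2,E_4,E_6]$ of quasimodular forms, and put $\partial\eta=0$.

\begin{Thm}\label{thm:mod}
For $k\neq0$ the series $\eta^{12\ell\cdot k}F_{g,k}$ is a quasimodular form of
weight $2g-2+6\,\ell\cdot k$, and
\[
\partial F_{g,k}=-m(k)\,F_{g-1,k}-\frac12\sum_{\substack{g_1+g_2=g,\ k_1+k_2=k\\ k_1,k_2\neq0}}
(k_1\cdot k_2)\,F_{g_1,k_1}F_{g_2,k_2}.
\]
\end{Thm}

This anomaly equation was predicted in \cite{AS} and \cite{KMW}. Oberdieck and
Pixton (\cite{OP1}, \cite{OP2}) placed it in a conjectural framework for all
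elliptic fibrations and proved it for the Schoen threefold. A physical
derivation of the Jacobi property from monodromy is given in \cite{Sch}.

\medskip
We end the introduction with a sketch of the proofs and their sources. The
Fourier--Mukai transform turns torsion-free sheaves of rank $r'$ into two-term
complexes of another rank~$r$. In Section~\ref{sec:FM} we describe these
complexes exactly when $r+r'>J\cdot k$. For $r=r'=1$ they are a variant of the
$\pi$-stable pairs of \cite{OS}, and the idea of trading curves for sheaves of
higher rank is due to Bridgeland and Maciocia (\cite{BM}). In
Section~\ref{sec:ell} we return from complexes to sheaves of rank $r$ by
wall-crossing, in the manner of \cite{Br}, \cite{To} and \cite{BCR}; see also
\cite{BuM}. This only changes the region in which the series is expanded. Now
consecutive denominators of the Farey sequence of order $K$ add up to more than
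$K$. Hence the two steps can be repeated along that sequence, from $0/1$ to $1/1$.

For Theorem~\ref{thm:mod} we realize $X$ as a fixed component of a $\CC^*$-action
on a fibration $Y\to B$ with relatively ample anticanonical class. The invariants
of $Y$ over a given base class are Laurent polynomials for dimension reasons.
Localization writes them as graph sums (Section~\ref{sec:graph}), which we invert
with a quasimodular propagator (Section~\ref{sec:mod}). A similar blowup was used
by Fan and Lee (\cite{FL}), and a similar dimension argument by Chang, Guo and Li
(\cite{CGL}) for the quintic. The graph sums are those of Givental
(\cite{Gi2}, \cite{CGT}), taken relative to $B$ as in \cite{OP2}.

\subsection*{Notation}
Curve classes are taken modulo torsion, and $0$ counts as effective. We write
$\sigma$ also for the image of the section and usually omit $\pi^*$. Thus
$\sigma^2=-\ell\sigma$ and $W^2=\ell^2/4$. The fibrewise inversion of $X$ is
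denoted by $\iota$, and $D_q=q\,\partial/\partial q$.

\section{Sheaves of higher rank and their transforms}\label{sec:FM}

The aim of this section is the correspondence between sheaves and pairs in
Proposition~\ref{prop:corr}. It rests on the positivity of a divisor class
$\kappa$, which extends the base class $k$ to higher rank.

\subsection{The Fourier--Mukai transform}
Let $\sT$ be the twist by $\cO_X(\sigma)$ and let $\Phi$ be the transform whose
kernel is the normalized Poincar\'e sheaf on $X\times_BX$. A sheaf $E$ is called
$\WIT_i$ if $\Phi(E)[i]$ is a sheaf. We use the following facts
(\cite{BM}, \cite{BK}, \cite[Section~1]{OS}).
\begin{itemize}
\item[(F1)] $\Phi$ is an autoequivalence of $D^b(X)$ that commutes with base
change and with twists by $\Pic(B)$. We have $\Phi^2=\iota^*(-)\otimes\omega_B[-1]$,
$L\sigma^*\circ\Phi=R\pi_*$ and $\Phi(\cO_\sigma)=\cO_X$.
\item[(F2)] The $\WIT_0$ and the $\WIT_1$ sheaves form a torsion pair on
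$\Coh(X)$. If $E$ is $\WIT_i$, then $\Phi(E)[i]$ is $\WIT_{1-i}$.
\item[(F3)] A semistable sheaf supported on fibres is $\WIT_0$ if $\chi>0$ and
$\WIT_1$ if $\chi\leq0$. Its transform is semistable.
\end{itemize}
To $E\in D^b(X)$ we attach the class
\[
\cl(E)=(\ch L\sigma^*E,\ \ch R\pi_*E)\in H^*(B,\QQ)^2
\]
with components $\cl_i(E)\in H^{2i}(B,\QQ)^2$. The pair $\cl_0(E)$ consists of the
rank and the fibre degree. Given $\cl_0$ and $\cl_1$, the last component is
equivalent to the numbers
\[
d(E)=-\sigma\cdot\ch_2(E),\qquad n(E)=-\chi(E).
\]
By (F1) and the sequence $0\to\cO_X\to\cO_X(\sigma)\to\sigma_*\omega_B\to0$ the
two functors act on classes by
\begin{equation}\label{eq:action}
\Phi(\mathbf r,\mathbf a)=(\mathbf a,\,-e^{-\ell}\mathbf r),\qquad
\sT(\mathbf r,\mathbf a)=(e^{-\ell}\mathbf r,\ \mathbf a+e^{-\ell}\mathbf r).
\end{equation}

A \emph{standard bundle} is an object $V$ obtained from $\cO_X$ by applying
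$\sT^{\pm1}$ and $\Phi$, the latter only when the fibre degree is positive. The
entries of $\cl_0(V)=(r,a)$ are coprime. By (F3) the derived restriction of $V$
to any fibre is a stable sheaf of rank $r>0$. It is also a perfect complex, so
$V$ is a vector bundle. On the generic fibre $\sT$ and $\Phi$ preserve the
subgroup of $K$-theory spanned by $\cO$ and $\cO_\sigma$. Hence $\det V$
restricts there to $\cO(a\sigma)$.

\subsection{Positivity and boundedness}
We call a sheaf $Q$ \emph{vertical} if its support does not dominate $B$. For an
integral curve $C\subset B$, filter $Q$ by the powers of the ideal of $C$ and
restrict the graded pieces to the fibre over the generic point of $C$. Let $r_C$
and $a_C$ be the sums of their ranks and of their Euler characteristics. Then
\[
\cl_1(Q)=\sum_C\,(r_C,a_C)\,[C].
\]
We have $r_C\geq0$, and $a_C\geq0$ if $r_C=0$. Moreover $\dim Q\leq1$ if and only
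if all $r_C$ vanish.

Fix a standard bundle $V$ with $\cl_0(V)=(r,a)$. An object $E$ has \emph{type $V$}
if it is isomorphic to $V$ on the generic fibre. For such an object we write
$\cl_1(V)-\cl_1(E)=(D,D')$ and put
\[
\kappa(E)=rD'-aD\ \in H^2(B,\QQ).
\]
This class does not change if we twist $E$ by $\Pic(B)$, or if we apply $\Phi$ or
$\sT$ to both $E$ and $V$. For $V=\cO_X$ and the ideal sheaf of a curve of class
$\beta$ it equals $\pi_*\beta$. If $\cl(E')=\cl(E)-\cl(Q)$ with $Q$ vertical, then
\begin{equation}\label{eq:kappa}
\kappa(E')=\kappa(E)+\sum_C\,(ra_C-ar_C)\,[C].
\end{equation}

\begin{Lemma}\label{lem:bound}
For a torsion-free sheaf $E$ of type $V$ the class $\kappa(E)$ is effective.
Fix the numerical class of $c_1(E)$ and an upper bound for $J\cdot\kappa(E)$. Then
$d(E)$ is bounded below, $n(E)$ is bounded below for each value of $d(E)$, and the
sheaves with given $d(E)$ and $n(E)$ form a bounded constructible family.
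\end{Lemma}

\begin{proof}
The sheaf $\pi_*\mathcal Hom(E,V)$ is reflexive of rank one, so it is a line bundle
$\cM^{-1}$. The tautological map $E\to V\otimes\cM$ is injective, its cokernel $Q$
is vertical, and it does not vanish identically on any $\pi^{-1}(C)$. Over the
generic point of $C$, every non-zero graded piece of $Q$ is therefore a proper
quotient of a stable bundle. Its rank $r'$ and Euler characteristic $a'$ satisfy
$r'<r$ and $ra'-ar'\geq1$. By \eqref{eq:kappa} the class $\kappa(E)$ is effective,
and $\sum r_C\,J\cdot C\leq r\,J\cdot\kappa(E)$.

Under the given bounds there are thus finitely many possibilities for $\cl_1(Q)$.
Since $c_1(E)$ is fixed and $H^1(B,\cO_B)=0$, the same holds for $\cM$. Consider the
Hilbert polynomial of $Q$ for an ample class $\sigma+NJ$. Its quadratic coefficient
takes finitely many values. Its linear and constant coefficients differ from $d(E)$
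and $n(E)$ by bounded amounts. For quotients of a fixed sheaf, each coefficient of
the Hilbert polynomial is bounded below once the higher ones are bounded
(\cite[Section~2]{Gr}). This gives the two lower bounds. For given $d$ and $n$ the
sheaves are parametrized by finitely many components of Quot schemes.
\end{proof}

\subsection{Pairs}
Let $\Coh_{\leq1}$ be the category of sheaves of dimension at most one. Let $\cA$
be the abelian category of complexes $E$ with cohomology in degrees $0$ and $1$
such that $H^1(E)\in\Coh_{\leq1}$ and $H^0(E)$ has no non-zero subsheaf in
$\Coh_{\leq1}$. It is a tilt of $\Coh(X)$ and contains $\Coh_{\leq1}[-1]$ as a Serre
subcategory. Following \cite{BCR}, we attach a moduli problem to each torsion pair
$(\cT,\cF)$ on $\Coh_{\leq1}$. A \emph{$\cT$-pair} of type $V$ is an object
$E\in\cA$ of type $V$ such that $H^0(E)$ is torsion-free and
\[
\Hom(\cT[-1],E)=0,\qquad \Hom(E,\cF[-1])=0 .
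\]
The last condition says that $H^1(E)\in\cT$. We need three torsion classes
\[
0\ \subset\ \cT_+\ \subset\ \cT_\pi .
\]
The $0$-pairs are the torsion-free sheaves. The class $\cT_+$ consists of the
sheaves all of whose Harder--Narasimhan factors have $\chi>0$, and $\cF_+$ of those
all of whose factors have $\chi\leq0$. The classes $\cT_\pi$ and $\cF_\pi$ consist
of the $\WIT_0$ and the $\WIT_1$ sheaves in $\Coh_{\leq1}$. A sheaf in
$\Coh_{\leq1}$ whose support maps onto a curve is $\WIT_0$ over the generic points
of that curve. So by (F3) the class $\cF_\pi$ consists of the sheaves in $\cF_+$
that are supported on fibres.

\begin{Prop}\label{prop:corr}
Let $V$ be a standard bundle with $\cl_0(V)=(r,a)$ and $a>0$. Among objects with
$J\cdot\kappa<r+a$, the functor $\Phi$ maps the torsion-free sheaves of type $V$
bijectively onto the $\cT_\pi$-pairs of type $\Phi(V)$.
\end{Prop}

\begin{proof}
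We begin with an observation. Suppose that $J\cdot\kappa(E)<r+a$, that $Q$ is a
vertical $\WIT_1$ sheaf, and that $\cl(E)-\cl(Q)$ is the class of a torsion-free
sheaf of type $V$. We claim that $\widehat Q=\Phi(Q)[1]$ lies in $\cT_\pi$. Indeed,
the invariants of $\widehat Q$ along $C$ are $(-a_C,r_C)$, so $a_C\leq0$. All
coefficients $ra_C-ar_C$ in \eqref{eq:kappa} are therefore non-positive. If
$a_C<0$, then $r_C>0$ and the coefficient of $C$ is at most $-(r+a)$. This
contradicts Lemma~\ref{lem:bound}. Hence all $a_C$ vanish and $\dim\widehat Q\leq1$.

Let $E$ be torsion-free of type $V$ and let $Q$ be its $\WIT_1$ quotient. It is
vertical since $a>0$. By the observation, $H^1(\Phi E)=\widehat Q$ lies in $\cT_\pi$.
For a vertical sheaf $G$ the complex $\Phi^{-1}G$ has vertical cohomology in
degrees $-1$ and $0$, so $\Hom(G,\Phi E)=0$. Thus $H^0(\Phi E)$ is torsion-free. For
$G\in\cT_\pi$ the object $\Phi^{-1}G[-1]$ is a vertical sheaf, so
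$\Hom(G[-1],\Phi E)=0$. Hence $\Phi E$ is a $\cT_\pi$-pair.

Conversely let $P$ be a $\cT_\pi$-pair. The sheaf $H^0(P)$ is torsion-free and
generically $\WIT_1$, hence $\WIT_1$, while $H^1(P)$ is $\WIT_0$. Therefore
$E=\Phi^{-1}P$ is a sheaf. Its torsion subsheaf $Q$ is vertical. The $\WIT_0$ part
of $Q$ vanishes, since its transform is a vertical sheaf and has no non-zero map
to~$P$. The observation applies to $Q$ and gives $\Phi(Q)\in\cT_\pi[-1]$. So the
inclusion $Q\to E$ is zero.
\end{proof}

\section{The elliptic transformation law}\label{sec:ell}

We first show that sheaves and $\cT_\pi$-pairs of the same type have essentially
the same generating function. We then alternate this comparison with
Proposition~\ref{prop:corr}.

\subsection{Wall-crossing}
To \emph{count} a bounded constructible family of simple complexes means to take
its Euler characteristic, weighted by the Behrend function of the moduli space of
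simple complexes. Counts are invariant under autoequivalences. We use two results
on motivic Hall algebras.
\begin{itemize}
\item[(H1)] The objects of $\cA$ form an open substack of the stack of complexes.
The weighted Euler characteristic is a Poisson homomorphism from the semiclassical
Hall algebra of $\cA$ to the torus with bracket
$\{e^v,e^{v'}\}=(-1)^{\chi(v,v')}\chi(v,v')\,e^{v+v'}$
(\cite[Section~2]{To}, \cite[Section~5]{BCR}).
\item[(H2)] If $1_\mu$ is the stack of semistable sheaves of slope $\mu$ in
$\Coh_{\leq1}$, then $(\LL-1)\log 1_\mu$ is regular. Its integrals $N_{n,\beta}$ do
not depend on the polarization, and so $N_{n+D\cdot\beta,\beta}=N_{n,\beta}$ for
every divisor $D$ (\cite[Section~6.4]{JS}, \cite[Section~6]{Br}).
\end{itemize}

Let $V=\Phi(V')$, where $V'$ and $V$ are standard bundles of ranks $r'$ and $r$. In
this subsection all objects have type $V$ and a fixed numerical first Chern class
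$c$, and we work modulo classes with $J\cdot\kappa\geq r+r'$. Let $\sP(\cT)$ be the
sum over all numerical classes $v$ of $e^v$ times the count of $\cT$-pairs of
class $v$. If $\gamma$ is the class of a sheaf in $\Coh_{\leq1}$ with invariants
$(\beta,n)$, then $\chi(v,\gamma)=rn-c\cdot\beta$ does not depend on $v$. The maps
$e^v\mapsto(-1)^{\chi(v,\gamma)}e^{v-\gamma}$ are thus multiplicative in $\gamma$,
and we denote them by $\mathsf z^\beta x^n$. Put
\[
c_{n,\beta}=\pm(rn-c\cdot\beta)N_{n,\beta},\qquad
\sF=\exp\Bigl(\sum_{\pi_*\beta=0,\ n>0}c_{n,\beta}\,\mathsf z^\beta x^n\Bigr).
\]
The global sign depends on conventions and plays no role.

\begin{Prop}\label{prop:wall}
Let $k$ be effective with $J\cdot k<r+r'$. Then the part with $\kappa=k$ of
$\sF^{-1}\sP(0)-\sP(\cT_\pi)$ is annihilated by
\[
\mathfrak d_k(x)=\prod_l\ \prod_{1\leq s\leq k_l/r}(1-x^s)^2 .
\]
\end{Prop}

\begin{proof}
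\emph{Hall algebra identities.} Let $\cT_1\subset\cT_2$ be torsion classes and
$\cW=\cT_2\cap\cF_1$. Consider the $E\in\cA$ with torsion-free $H^0(E)$ and
$\Hom(\cT_1[-1],E)=\Hom(E,\cF_2[-1])=0$. Each of them lies in unique exact sequences
\begin{equation}\label{eq:two}
0\to G[-1]\to E\to P_2\to0,\qquad 0\to P_1\to E\to G'[-1]\to0
\end{equation}
with $G,G'\in\cW$ and $P_i$ a $\cT_i$-pair. Here $G'$ is the $\cF_1$-quotient of
$H^1(E)$, and $G[-1]$ is the maximal subobject in $\cT_2[-1]$. The latter exists
because a subobject in $\Coh_{\leq1}[-1]$ is an extension of a subsheaf of $H^1(E)$
by a subsheaf of $H^0(E)^{\vee\vee}/H^0(E)$, so ascending chains stop. Conversely,
every extension as in \eqref{eq:two} satisfies the conditions on $E$. Writing
$\mathcal P(\cT)$ for the stack of pairs, we obtain
\begin{equation}\label{eq:hall}
1_{\cT_+}*\mathcal P(\cT_+)=\mathcal P(0)*1_{\cT_+},\qquad
1_{\cW}*\mathcal P(\cT_\pi)=\mathcal P(\cT_+)*1_{\cW},
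\end{equation}
where now $\cW=\cT_\pi\cap\cF_+$. Since $\cF_\pi\subset\cF_+$, we also have
$1_{\cF_+}=1_\cW*1_{\cF_\pi}$.

\emph{Finiteness.} An extension by $G[-1]$, with $G$ of class $(\beta,n)$, adds
$(r\pi_*\beta,\sigma\cdot\beta,n)$ to $(\kappa,d,n)$. By Lemma~\ref{lem:bound}
applied to $H^0(E)$, all the objects above have $\kappa$ effective and $d$ bounded
below. So only finitely many $\beta$ contribute to given $(\kappa,d)$. Fix
$(\kappa,d)$. The $0$-pairs have $n$ bounded below. The $\cT_\pi$-pairs are
transforms of sheaves $E'$ by Proposition~\ref{prop:corr}, and $n+d(E')$ is constant
by \eqref{eq:action}. So they have $n$ bounded above. In both cases the family is
bounded and constructible for each $n$. A $\cT_+$-pair occurs as $E$ in
\eqref{eq:two} for both inclusions $0\subset\cT_+$ and $\cT_+\subset\cT_\pi$. Hence
the $\cT_+$-pairs with given $(\kappa,d)$ form a bounded family, with only finitely
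many values of $n$. This family is constructible by induction on the class: in the
first identity \eqref{eq:hall} it is what remains of the right side after removing
the extensions with $G\neq0$. The first identity thus holds in the completion in
which $n$ is bounded below, and the second one in the opposite completion.

\emph{Integration.} An endomorphism of a $\cT$-pair that vanishes on the generic
fibre has image in $\cT[-1]\cap\cF[-1]=0$. Hence pairs are simple. They are images
of rank one objects under an autoequivalence, so their $\CC^*$-gerbes are trivial
and $(\LL-1)\mathcal P(\cT)$ is regular. Write $1_{\cT_+}$, $1_{\cF_+}$ and
$1_{\cF_\pi}$ as products over slopes. For $\cF_\pi$ the logarithm of each factor
is the part of $\log1_\mu$ with $\pi_*\beta=0$. Then (H1) and (H2) turn the
conjugations \eqref{eq:hall} into
\[
\sP(0)=\sF\,\exp\Bigl(\sum_{\pi_*\beta\neq0}h^+_\beta\,\mathsf z^\beta\Bigr)\sP(\cT_+),\qquad
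\sP(\cT_\pi)=\exp\Bigl(\sum_{\pi_*\beta\neq0}h^-_\beta\,\mathsf z^\beta\Bigr)\sP(\cT_+),
\]
where $h^+_\beta=\sum_{n>0}c_{n,\beta}x^n$ and $h^-_\beta=-\sum_{n\leq0}c_{n,\beta}x^n$.

\emph{Denominators.} For each $\beta$ choose an index $l$ such that
$s(\beta)=J_l\cdot\beta$ is positive. By (H2) the sequence $c_{n,\beta}$ is a linear
function times a function of period $s(\beta)$. Hence $(1-x^{s(\beta)})^2h^\pm_\beta$
is the same Laurent polynomial for both signs. If a product
$\prod_ah^\pm_{\beta_a}$ contributes to $\kappa=k$, then $k-r\sum\pi_*\beta_a$ is
effective. The numbers $s(\beta_a)$ that belong to an index $l$ therefore add up to
at most $k_l/r$. So $\prod_a(1-x^{s(\beta_a)})^2$ divides $\mathfrak d_k(x)$. Since
$\sP(\cT_+)$ is a Laurent polynomial in $x$ for each $(\kappa,d)$, the claim follows.
\end{proof}

\subsection{The Farey sequence}
Fix an effective class $k$ and an integer $K\geq\max(1,J\cdot k)$. Let
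$0=\theta_0<\theta_1<\cdots$ be the non-negative reduced fractions
$\theta_i=b_i/r_i$ with $r_i\leq K$, and let $\theta_\nu=1$. Recall that
\[
r_{i-1}b_i-r_ib_{i-1}=1,\qquad r_{i-1}+r_i>K .
\]
We define autoequivalences $g_0=\sT^K$ and
$g_i=\sT^{(r_{i-1}+r_{i+1})/r_i}\,\Phi\,g_{i-1}$. On $\cl_0$, and on $(d,n)$ for
objects supported on fibres, $g_i$ and $\Phi g_{i-1}$ act by the matrices
\begin{equation}\label{eq:mat}
\begin{pmatrix}r_i&b_i\\ r_{i+1}&b_{i+1}\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}r_i&b_i\\ -r_{i-1}&-b_{i-1}\end{pmatrix}.
\end{equation}
In particular $V_i=g_i(\cO_X)$ is a standard bundle with $\cl_0(V_i)=(r_i,r_{i+1})$.
The ideal sheaf of a curve with $\pi_*\beta=k$, $\sigma\cdot\beta=d$ and Euler
characteristic $n$ has class
\[
v(k,d,n)=\bigl(1-d\,[\mathrm{pt}],\ \ 1-e^{-\ell}-k-(n-\tfrac12\ell\cdot k)[\mathrm{pt}]\bigr).
\]
Let $\sD^{(i)}_k$ be the series in which $q^d(-p)^n$ has as its coefficient the count
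of torsion-free sheaves of type $V_i$ and class $g_i\,v(k,d,n)$. Then $\sD^{(0)}_k$
equals $q^{-\ell\cdot k/2}\DT_k$ up to a non-zero factor independent of $k$, which
accounts for the torsion in $\Pic(B)$. By Lemma~\ref{lem:bound} the series
$\sD^{(i)}_k$ lies in the field
\[
\mathbb F_i=\QQ((x_i))((y_i)),\qquad x_i=q^{-b_i}p^{r_i},\quad y_i=q^{b_{i+1}}p^{-r_{i+1}} .
\]
The $y_i$-degree of $q^dp^n$ is $r_i(d+\theta_in)$. The space of all formal series
whose $y_i$-degree is bounded below is a module over the subring
$\mathcal R_i=\QQ[x_i^{\pm1}]((y_i))$.

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
Let $1\leq i\leq\nu$. By Proposition~\ref{prop:corr} the series $\sD^{(i-1)}_k$ counts
$\cT_\pi$-pairs of type $\Phi(V_{i-1})$. The series $\sD^{(i)}_k$ counts torsion-free
sheaves of the same type and classes. A sheaf on fibres whose class is the image of
$(d,n)$ under $\Phi g_{i-1}$ has Euler pairing $\pm n$ with these objects. So its
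operator $\mathsf z^\beta x^{n'}$ is multiplication by $q^dp^n$. In particular $x$
becomes $x_i$. By \eqref{eq:mat}, $\sF$ becomes a series $\sF_i$ that does not depend
on $k$ and whose non-constant terms satisfy $d+\theta_in\geq0>d+\theta_{i-1}n$.
Proposition~\ref{prop:wall}, for $k$ and for the class $0$, gives
\begin{equation}\label{eq:step}
\mathfrak d_k(x_i)\,\bigl(\sF_i^{-1}\sD^{(i)}_k-\sD^{(i-1)}_k\bigr)=0,\qquad
\sD^{(i)}_0=\sF_i\,\sD^{(i-1)}_0 .
\end{equation}

The structure sheaf of a subscheme supported on fibres is filtered by quotients of
structure sheaves of fibres, so it has $\chi\geq0$. Thus $\sD_0^{(0)}$ is supported
in $d,n\geq0$. By induction $\sD^{(i)}_0$ has a non-zero constant term and is
supported in the cone $n\geq0$, $d+\theta_in\geq0$. The same holds for its inverse.
Since $\theta_{i-1}<\theta_i$, it follows that $\sD^{(i-1)}_0$ is a unit of
$\mathcal R_i$. Put $Z^{(i)}=\sD^{(i)}_k/\sD^{(i)}_0\in\mathbb F_i$. Dividing
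\eqref{eq:step} by this unit gives $\mathfrak d_k(x_i)(Z^{(i)}-Z^{(i-1)})=0$.

The product defining $\Theta_k$ converges in $\mathcal R_i$. Its factor
$\phi_{-2,1}(q,p^{sr_i})$ contains $(1-x_i^{-s})^2$. So $\mathfrak d_k(x_i)$ divides
$\Theta_k$ in $\mathcal R_i$, and we obtain equalities of formal series
\begin{equation}\label{eq:chain}
\Theta_kZ^{(0)}=\Theta_kZ^{(1)}=\dots=\Theta_kZ^{(\nu)} .
\end{equation}

It remains to identify $Z^{(\nu)}$. By \eqref{eq:action} the functors $\Phi^2$ and
$(\Phi\sT)^3$ act on classes as the scalars $-e^{-\ell}$ and $-e^{-3\ell}$. These
words are the defining relations of $\mathrm{PSL}(2,\ZZ)$. Hence the action of a word
in $\Phi$ and $\sT$ is determined, up to a power of $e^\ell$, by its action on
$\cl_0$. On $\cl_0$ the functor $\sT^{-K}g_\nu$ agrees with $\sT\Phi\sT$, and it maps
$\cO_X$ to a line bundle from $B$. After a twist by $\Pic(B)$ it therefore acts by
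\[
(\mathbf r,\mathbf a)\mapsto e^k\,(\mathbf a+e^{-\ell}\mathbf r,\ \mathbf a),\qquad
v(k,d,n)\mapsto v(k,\,d+n+m,\,n+2m),
\]
where $m=m(k)$. So $\sD^{(\nu)}_k$ counts the same sheaves as $\sD^{(0)}_k$, and
$Z^{(\nu)}(q,p)=q^mp^{-2m}Z^{(0)}(q,p/q)$. The Jacobi form $\Theta_k$ is invariant
under the same substitution with $m$ replaced by its index $\bar m-m$. By
\eqref{eq:chain} the coefficients $c(d,n)$ of $\Theta_kZ^{(0)}$ satisfy
\[
c(d,n)=c(d+n+\bar m,\ n+2\bar m).
\]
This is the transformation law. As $d$ is bounded below on the support, so are
$d\pm n+\bar m$. Hence $n$ is bounded for each $d$.
\end{proof}

\section{Graph sums on an auxiliary fibration}\label{sec:graph}

We turn to stable maps. In this section we construct the fibration $Y$ and express
its invariants as a graph sum over the fixed locus. Cohomology has complex
coefficients, Koszul signs are understood, and $[\,\cdot\,]_+$ denotes the part of a
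Laurent series in $z$ with non-negative exponents.

\subsection{Graph sums}
A triple $(g,n,k)$ with $k$ effective is \emph{stable} if $k\neq0$ or $2g-2+n>0$. A
\emph{system} on a vector space $\mathcal H$ with a non-degenerate pairing is a family
of symmetric $n$-linear forms $\Omega_{g,n,k}$ on $\mathcal H[[z]]$, one for each
stable triple, each depending on finitely many Taylor coefficients. We use the pairing
to identify operators with bivectors, and write $*$ for adjoints.

Let $R(z):\mathcal H'\to\mathcal H$ be a power series and let $P(z,w)=P(w,z)^*$ be a
power series of operators on $\mathcal H$, the \emph{propagator}. We define a system
$\GS(\Omega;R,P)$ on $\mathcal H'$ by summing, with weight $1/|\mathrm{Aut}|$, over
the connected graphs with $n$ legs whose vertices carry stable triples of total genus
$g$ and total class $k$. We place $\Omega$ at the vertices, $R$ on the legs and $P$ on
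the edges. The sum is finite. Substituting graphs into vertices gives
\begin{equation}\label{eq:comp}
\GS\bigl(\GS(\Omega;R,P);R',P'\bigr)=\GS\bigl(\Omega;\ RR',\ P+R(z)P'R(w)^*\bigr).
\end{equation}

\subsection{The blowup}
Let $\PP\to B$ be the $\PP^3$-bundle with homogeneous coordinates
$\zeta_0,\dots,\zeta_3$ of classes $H$, $H+2\ell$, $H+3\ell$, $H$. The Weierstrass
equation embeds $X$ in $\PP$ as
\[
\zeta_3=0,\qquad \mathsf f:=\zeta_0\zeta_2^2-\zeta_1^3-f_4\,\zeta_0^2\zeta_1-f_6\,\zeta_0^3=0,
\]
where $f_j$ is a section of $\omega_B^{-j}$.

\begin{Lemma}\label{lem:nef}
The classes $\ell$ and $\sigma+\ell$ are nef.
\end{Lemma}

\begin{proof}
If $\ell\cdot C<0$ for an integral curve $C$, then $f_4$ and $f_6$ vanish on $C$. Since
$X$ is smooth, $df_6$ has no zero on $C$. So $C$ is a smooth connected component of
$\{f_6=0\}$ and $C^2=6\ell\cdot C$. Adjunction gives $2g(C)-2=5\ell\cdot C\leq-5$, which
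is absurd. The second claim follows since $(\sigma+\ell)|_\sigma=0$.
\end{proof}

Let $Y$ be the blowup of $\PP$ along $X$. It is the smooth hypersurface
$\zeta_3\zeta_5=\mathsf f\,\zeta_4$ in a $\PP^1$-bundle over $\PP$. We let $\CC^*$
scale $\zeta_3$ and $\zeta_4$. The equivariant classes of $\zeta_3,\zeta_4,\zeta_5$ are
\[
H+t,\qquad H',\qquad H'+2H+6\ell-t .
\]
The fixed locus consists of a copy of $B$, the $\PP^2$-bundle $\{\zeta_4=0\}$, and the
copy $\jmath:X\to Y$ given by $\zeta_3=\zeta_5=0$. On $X$ we have $H=3\sigma$ and $H'=0$,
and the normal bundle has Chern roots $t+H$ and $-t+2H+6\ell$.

We give a curve class $\beta$ on $Y$ the weight
\[
x^{H\cdot\beta}y^{H'\cdot\beta}=(x/y^2)^{H\cdot\beta}\,y^{(H'+2H)\cdot\beta}.
\]
The classes $H$ and $H'+2H$ are globally generated over $B$. Their sum is relatively
ample and equals $c_1(Y)$ up to a class from $B$. For a fixed base class all sums below
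therefore converge in $\CC[[x/y^2,y]]$, after multiplication by a monomial. We
specialize $t=\sqrt{-1}$ and write $\mathcal H_Y$ for the specialized equivariant
cohomology. It is the direct sum of the cohomologies of the fixed components.

For a stable triple let $\bar\psi_i$ be the cotangent class pulled back from
$\overline M_{g,n}(B,k)$. We define a system on $\mathcal H_Y$ by
\[
\Omega^Y_{g,n,k}(a_1,\dots,a_n)=\sum_{\beta\mapsto k}x^{H\cdot\beta}y^{H'\cdot\beta}
\int_{[\overline M_{g,n}(Y,\beta)]^{\mathrm{vir}}}\prod_i\mathrm{ev}_i^*a_i(-\bar\psi_i).
\]
The $\bar\psi_i$ are nilpotent of an order independent of $\beta$. An equivariant
integral vanishes when the virtual dimension exceeds the degree of the integrand.
Hence \emph{the values of $\Omega^Y$ are Laurent polynomials in $x$ and $y$}.

\subsection{Localization}
We allow any number $j$ of \emph{extra points} with insertion $y\cdot1$ and weight
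$1/j!$. They are forgotten in the definition of $\bar\psi_i$, and so they do not change
$\Omega^Y$. A double bracket denotes genus zero invariants, summed over the classes
contracted in $B$ and over the extra points. Let
\[
L^Y(z)=1+\dbl{\frac{\cdot}{z-\psi},\ \cdot\ },\qquad \ve(z)=[\,zL^Y(z)1\,]_+-z ,
\]
where the second argument is the input. The coefficients of $L^Y$ are rational in $z$
and we expand them at $z=0$. We define $\Omega^\fix$ and $L^\fix$ on $\mathcal H_Y$ in
the same way from stable maps $f$ to the fixed locus. There we divide the virtual class
by the equivariant Euler class of $H^0-H^1$ of the pullback of the normal bundle, and the
extra points carry $\ve(-\psi)$.

\begin{Prop}\label{prop:loc}
The operator $R=(L^\fix)^{-1}L^Y$ is a power series in $z$ with $R(z)R(-z)^*=1$, and
\[
\Omega^Y=\GS\Bigl(\Omega^\fix;\ R,\ \frac{R(z)R(w)^*-1}{z+w}\Bigr).
\]
\end{Prop}

\begin{proof}
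In genus zero $\psi_1+\psi_2$ is the sum of the boundary divisors separating the two
points. By the splitting axiom both theories satisfy
\begin{equation}\label{eq:wdvv}
\dbl{\frac{\cdot}{z-\psi},\frac{\cdot}{w-\psi}}=\frac{L(z)L(w)^*-1}{z+w}.
\end{equation}
In particular $L(z)^{-1}=L(-z)^*$. For a power series $a$ put
$\hat a=[L^\fix(z)^{-1}a(z)]_+$. The theory of the fixed locus has two properties.
\begin{itemize}
\item[(a)] Inserting $a(-\psi_i)$ is the same as inserting $\hat a(-\bar\psi_i)$.
\item[(b)] We have $a(z)+\langle\!\langle\,\cdot/(z-\psi),\,a(-\psi)\rangle\!\rangle=L^\fix(z)\,\hat a(z)$.
\end{itemize}
It suffices to check them on the generating series $a=\gamma/(w+z)$, for which
$\hat a=L^\fix(w)^*\gamma/(w+z)$. Then (b) is \eqref{eq:wdvv}. Property (a) holds because
$\psi_i-\bar\psi_i$ is the divisor where the $i$-th point lies on a rational tail that is
contracted in $B$ and otherwise carries only extra points (compare \cite{KM}).

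Now apply virtual localization (\cite{GP}). Call a component of a fixed stable map
\emph{moving} if it does not map to the fixed locus. It is rational, is contracted in $B$
and has at most two special points. A \emph{vertex} is a connected component of the union
of the other components. A node between a vertex and a moving component has non-zero
smoothing weight. The localization contribution therefore factors at this node, with the
factor $1/(-\psi-\psi')$.

Forget the extra points and stabilize over $B$. The vertices that survive form a graph as
in the definition of $\GS$. The rest of the curve consists of rational trees contracted in
$B$, which are attached to these vertices along moving components. They are tails, legs or
edges. Let $\ve'(z)-y$, $\mathsf l(z)-1$ and $\mathsf e(z,w)$ be the contributions to the
series
\[
\dbl{\frac{\cdot}{z-\psi}},\qquad\dbl{\frac{\cdot}{z-\psi},\ \cdot\ },\qquad
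\dbl{\frac{\cdot}{z-\psi},\frac{\cdot}{w-\psi}}
\]
of $Y$ from the fixed loci where the points with a denominator lie on moving components.
At such points $\psi$ has non-zero weight, so these are power series in $z$ and $w$. A
surviving vertex thus receives the insertions $\ve'$ at any number of extra points,
$\mathsf l$ at its legs and $\mathsf e$ at its edges, all evaluated at $-\psi$.

In the remaining contributions to the three series, a point with a denominator lies on a
vertex. For the first series they contain only negative powers of $z$. By the string
equation that series is $zL^Y1-z-y$, so $\ve'=\ve$. For the second series (b) gives
$L^Y=L^\fix\,\hat{\mathsf l}$, so $\hat{\mathsf l}=R$. For the third, (b) in both variables
and \eqref{eq:wdvv} give
\[
L^Y(z)L^Y(w)^*=L^\fix(z)\bigl(1+(z+w)\,\hat{\mathsf e}(z,w)\bigr)L^\fix(w)^*.
\]
So $\hat{\mathsf e}$ is the stated propagator, and (a) completes the proof.
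\end{proof}

\section{Quasimodularity}\label{sec:mod}

We now solve Proposition~\ref{prop:loc} for the contribution of $X$. For this we compute
the genus zero operators in terms of modular forms of level three. On $X$ we give $z$ and
$w$ degree $1$ and $H^j(X)$ degree $j/2$, and we grade operators accordingly.

\subsection{Genus zero invariants of $X$}
The period and the mirror map of the plane cubic are
\[
\varpi=\sum_{d\geq0}\frac{(3d)!}{d!^3}\,\xi^d,\qquad
Q=\xi\exp\Bigl(\frac1\varpi\sum_{d\geq1}\frac{(3d)!}{d!^3}\sum_{j=d+1}^{3d}\frac3j\ \xi^d\Bigr).
\]
By the theory of cubic theta functions (\cite{BBG}), $\varpi=\sum_{a,b\in\ZZ}Q^{a^2+ab+b^2}$
is a modular form of weight one for $\Gamma_1(3)$ in the variable $Q$, and $\xi$ is a
Hauptmodul. With $q=Q^3$ one has
\begin{equation}\label{eq:cubic}
\eta(q)^{24}=\xi^3(1-27\xi)\varpi^{12},\quad E_4(q)=(1-24\xi)\varpi^4,\quad
3D_q\xi=\xi(1-27\xi)\varpi^2 .
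\end{equation}
The series $\xi$, $\varpi$ and $E_2=E_2(q)$ are algebraically independent. The ring
\[
\cK_0=\CC[\xi^{\pm1},(1-27\xi)^{-1},\varpi^{\pm1},E_2]\ \subset\ \CC((\xi))
\]
carries the derivations $\partial=12\,\partial/\partial E_2$ and
$\wt=\varpi\,\partial/\partial\varpi+2E_2\,\partial/\partial E_2$. We have
$12D_q\varpi=E_2\varpi-(1-36\xi)\varpi^3$ by \eqref{eq:cubic}, and $12D_qE_2=E_2^2-E_4$.
So $D_q$ preserves $\cK_0$, raises the weight by two, and $[\partial,D_q]=\wt$.

Let $L^X$ be the operator $L$ of $X$, with no twist and no extra points, and with fibre
classes weighted by $q^{\sigma\cdot\beta}$. Let $\star$ be the corresponding quantum
product. Since $X/\iota$ is a $\PP^1$-bundle over $B$, we have
\[
H^*(X)=H^*(B)\ \oplus\ H^-\ \oplus\ H^*(B)\,W,
\]
where $H^-$ is the anti-invariant part. Let $\sw$ act on the summands by $1$, $0$, $-1$,
and let $\Lambda=\pi^*\pi_*$. Then $\sw^*=-\sw$ and $\Lambda^*=\Lambda$.

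\begin{Lemma}\label{lem:anti}
The classes $\sigma$ and $\ell$ annihilate $H^-$, and $L^X$ is the identity on $H^-$.
\end{Lemma}

\begin{proof}
The section is fixed by $\iota$, which gives the claim for $\sigma$. Over any field, $\iota$
acts trivially on the rational Chow groups of a singular Weierstrass cubic. By noetherian
induction $\iota\times1$ acts trivially on the rational Chow groups of the part of
$X\times_BX$ over the discriminant. A correspondence supported there thus kills $H^-$. This
applies to multiplication by the discriminant class $12\ell$ and to $L^X-1$.
\end{proof}

Put $(c)_d=\prod_{j\leq d}(c+jz)/\prod_{j\leq0}(c+jz)$. We use Givental's mirror theorem
for a nef hypersurface with nef first Chern class in a smooth projective toric variety
(\cite{Gi1}). It says that if the hypergeometric series is $I=I_0(1+\tau_0/z+O(z^{-2}))$,
then $I/I_0$ is the series $L(z)1$ at the point $\tau_0\in H^{\leq2}$. The theorem is
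equivariant for the torus of the ambient variety. Hence it applies to the fibre classes of
a toric bundle, and then to a smooth hypersurface in that bundle by \cite{KKP}. For $X$ it
gives
\begin{equation}\label{eq:IX}
I^X:=\sum_{d\geq0}\xi^dI_d=\sL(\varpi\cdot1),\qquad
I_d=\frac{(3H+6\ell)_{3d}}{(H)_d(H+2\ell)_d(H+3\ell)_d},
\end{equation}
where $\sL=\xi^{-H/z}\rho^{\ell/z}q^{W/z}L^X$ for some $\rho\in\xi^{-3/2}(1+\xi\QQ[[\xi]])$.
Note that $3W=H+\frac32\ell$, so $\sL$ is a power series in $\xi$. Let
$\vartheta=\xi\,d/d\xi$. The quantum differential equation reads
\[
(z\vartheta+H)\circ\sL=\sL\circ\nabla,\qquad
\nabla=\frac{3\,(zD_q+W\star)}{(1-27\xi)\varpi^2}+(\vartheta\log\rho)\,\ell .
\]

\begin{Lemma}\label{lem:WW}
We have $W\star W=E_4\,\ell^2/4$, and we may take $\rho=\varpi^6/\eta(q)^{12}$.
\end{Lemma}

\begin{proof}
Since $H(H+3\ell)=0$ on $X$, the series $I^X$ is annihilated by
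$h(h+3\ell)-3\xi(3h+6\ell+z)(3h+6\ell+2z)$ with $h=z\vartheta+H$. Substitute $h=\nabla$, set
$z=0$ and complete the square. This gives
\[
\Bigl(\nabla|_{z=0}+\frac{(3-108\xi)\,\ell}{2(1-27\xi)}\Bigr)^2 1=\frac{9(1-24\xi)\,\ell^2}{4(1-27\xi)^2}.
\]
Invariants of non-zero fibre classes with an insertion from $B$ vanish, so
$\pi_*(W\star W)=\pi_*W^2=0$. Hence $W\star W\in H^*(B)$. The coefficient of $W$ in the
display now shows that $\rho^{\ell/z}=(\xi^3(1-27\xi))^{-\ell/2z}$. The other coefficient
determines $W\star W$, and we conclude by \eqref{eq:cubic}.
\end{proof}

\subsection{Genus zero invariants of $Y$}
The involution $\iota$ extends to $Y$ by $\zeta_2\mapsto-\zeta_2$.

\begin{Lemma}\label{lem:Y}
\begin{itemize}
\item[i)] With the sum over $d\geq0$ and $j\geq-2d$ we have
\[
L^Y1=\sum\frac{x^dy^j\,(H'+3H+6\ell)_{3d+j}}
{(H)_d(H+2\ell)_d(H+3\ell)_d(H+t)_d\,(H')_j\,(H'+2H+6\ell-t)_{2d+j}} .
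\]
\item[ii)] For an invariant class $\gamma$, the series $L^Y\gamma$ is obtained from $L^Y1$ by
a polynomial in $zx\partial_x+H$ and $zy\partial_y+H'$ with coefficients in $H^*(B)[z,x/y^2,y]$.
\item[iii)] The map $\jmath^*$ identifies the anti-invariant part of $\mathcal H_Y$ with $H^-$,
and $L^Y$ is the identity on it.
\end{itemize}
\end{Lemma}

\begin{proof}
We keep $t$ as a variable and give $t$, $x/y^2$ and $y$ degree one. The sum in i) is
$1+y/z+O(z^{-2})$ at $z=\infty$, so i) is the mirror theorem.

The invariant cohomology is a free $H^*(B)[t]$-module spanned by monomials in $H$ and $H'$.
By the quantum differential equation, the corresponding monomials in the two operators map
$L^Y1$ to $L^Y\gamma'$. Here $\gamma'$ is homogeneous and congruent to the monomial modulo
$(x/y^2,y)$. The graded Nakayama lemma gives ii).

The other two fixed components have no anti-invariant cohomology, which gives the first claim
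of iii). By the blowup formula the anti-invariant part is $H^-[t]$. The two-point invariants
of a class $\beta$ act on it through cycles on $X\times_BX$ of dimension at least
$2+c_1(Y)\cdot\beta$. If $c_1(Y)\cdot\beta\geq2$, these are multiples of $[X\times_BX]$ and act
by zero. Curves of weight $x/y^2$ lie in $\{\zeta_4=0\}$ and also act by zero. Curves of weight
$y$ are the fibres of the exceptional divisor and act by $-1$. So the quantum products with $H$
and $H'$ are $0$ and $-y$, and without extra points $L$ equals $e^{-y/z}$. The extra points
multiply it by $e^{y/z}$.
\end{proof}

As in \cite{CG} we normalize by Stirling series. For $w=\pm t$, with $\log(\pm t)=\pm\pi i/2$, let
\[
\log\Gamma_z(w+c)=\frac1z\int_0^c\log(w+c')\,dc'+\frac{\log(w+c)}2
+\sum_{j\geq1}\frac{B_{2j}}{2j(2j-1)}\Bigl(\frac z{w+c}\Bigr)^{2j-1},
\]
so that $\Gamma_z(w+c+z)=(w+c+z)\Gamma_z(w+c)$. Put
\[
G(z)=\frac1{\Gamma_z(t+H)\,\Gamma_z(-t+2H+6\ell)},\qquad
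G_0=\bigl((t+H)(-t+2H+6\ell)\bigr)^{-1/2}.
\]
Then $G(z)G(-z)=G_0^2$ is the inverse Euler class of the normal bundle of $X$. Up to terms of
positive degree we have $G_0=1$ and $G=e^{\upsilon_0/z}$, where
$\upsilon_0=-H\log t-(2H+6\ell)\log(-t)$. Lemma~\ref{lem:Y}~i) gives
\begin{equation}\label{eq:GI}
G\,\jmath^*L^Y1=\sum_{d\geq0}x^dI_d\,\exp\bigl(S(H+dz,\ell,z)/z\bigr),
\end{equation}
where
\[
e^{S(h,\ell,z)/z}=\frac{\mathsf K}{\Gamma_z(t+h)\Gamma_z(-t+2h+6\ell)},\qquad
\mathsf K=\sum_{j\geq0}\frac{(3h+6\ell)_j}{(2h+6\ell-t)_j}\,\frac{y^j}{j!\,z^j}.
\]
We claim that $S\in\CC[[y,h,\ell,z]]$ and $S(0,0,0)=0$. This is clear for the Gamma factors. By
Kummer's equation $f=zy\partial_y\log\mathsf K$ satisfies
\[
f^2+zy\partial_yf+(2h+6\ell-t)f=y\,(f+3h+6\ell+z).
\]
Since $2h+6\ell-t$ is a unit, the $y$-coefficients of $f$ lie in the ideal $(h,\ell,z)$ of
$\CC[[h,\ell,z]]$ by induction. This proves the claim.

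Write $S=S_1h+S_2\ell+S_3z+S_{\geq2}$ with $S_1,S_2,S_3\in\CC[[y]]$. From now on we set
\[
\xi=xe^{S_1},\qquad\KK=\CC((y)),\qquad\cK=\KK\otimes_\CC\cK_0\subset\KK((x)),\qquad
\alpha=e^{S_3}\varpi .
\]
We extend $\partial$ and $\wt$ to $\cK$ by $\KK$-linearity. The values of $\Omega^Y$ lie in $\cK$
and are killed by both derivations. Define a divisor class $\upsilon$ and an operator
$M:\mathcal H_Y\to H^*(X)$ by
\[
e^{\upsilon/z}L^X=e^{(S_1H+S_2\ell)/z}\,\sL,\qquad M=(e^{\upsilon/z}L^X)^{-1}\,G\,\jmath^*L^Y .
\]
For a class $\beta$ on $X$ with $\pi_*\beta=k$ we then have
\begin{equation}\label{eq:nov}
x^{H\cdot\beta}e^{\upsilon\cdot\beta}=(e^{S_2}\rho)^{\ell\cdot k}\,q^{W\cdot\beta}.
\end{equation}

\begin{Prop}\label{prop:M}
The operator $M$ has entries in $\cK((z))$ and satisfies $\partial M=z\Lambda M$ and
$\wt M=\sw M$. There is a linear map $s:H^*(X)\to\mathcal H_Y$ such that $Ms$ is, up to terms of
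positive degree, an operator $M_0$ of degree zero that is invertible over $\cK[z]$.
\end{Prop}

\begin{proof}
On anti-invariant classes $M=\jmath^*$ by Lemmas~\ref{lem:anti} and~\ref{lem:Y}, because
$\Gamma_z(t)\Gamma_z(-t)=1$. By \eqref{eq:IX} and \eqref{eq:GI} we have
\[
M1=\exp\bigl(S_{\geq2}(\nabla,\ell,z)/z\bigr)(\alpha\cdot1).
\]
Applying $zy\partial_y$ to \eqref{eq:GI} multiplies the summands by the power series
$y\partial_yS$. So by Lemma~\ref{lem:Y}~ii), for every invariant $\gamma$ the vector $M\gamma$ is a
sum of terms of degree $\geq0$ of the form $c\,z^a\nabla^b(\varpi\cdot1)$ with
$c\in H^*(B)\otimes\KK[\xi]$, with finitely many terms in each degree.

Consider the vectors $v=v_0+v_1W$ for which $v_0$ and $v_1$ have weights $1$ and $-1$,
$\partial v_0=zv_1$ and $\partial v_1=0$. These are the conditions $\wt v=\sw v$ and
$\partial v=z\Lambda v$. They hold for $\varpi\cdot1$. By Lemma~\ref{lem:WW},
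\[
(zD_q+W\star)v=\bigl(zD_qv_0+\tfrac14E_4\ell^2v_1\bigr)+(zD_qv_1+v_0)\,W .
\]
Together with $[\partial,D_q]=\wt$ this shows that $\nabla$ preserves the conditions. The first
statement follows.

Let $s$ be $H^*(B)$-linear with $s(1)=1$ and $s(H)=H$, and let it be inverse to $\jmath^*$ on $H^-$.
We have $MH=\nabla M1$. So $M_0$ is triangular, with diagonal entries $\alpha$,
$\alpha/((1-27\xi)\varpi^2)$ and $1$.
\end{proof}

\subsection{Inverting the graph sum}
We first record the lowest order terms of the fixed theory on $X$. By \eqref{eq:GI} the series
$\jmath^*L^Y1$ equals $\alpha\,e^{(\upsilon-\upsilon_0)/z}L^X1$ up to terms of positive degree. Hence
\[
z+\jmath^*\ve(z)=\alpha\,(z+\upsilon-\upsilon_0)+(\text{terms of degree}\geq2).
\]
Since $-t^2=1$, the twisting class is $e^{\upsilon_0\cdot\beta}$ plus terms of positive degree. The
virtual dimension of $\overline M_{g,n}(X,\beta)$ is $n$. The dilaton and divisor equations and
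\eqref{eq:nov} therefore give the following.
\begin{itemize}
\item[(V1)] The part of $\Omega^\fix_{g,n,k}$ on $X$ vanishes on arguments of total degree greater
than $n$. On classes $\gamma_i\in H^*(X)$ of total degree $n$ it equals
\begin{equation}\label{eq:lead}
\alpha^{2-2g-n}\,(e^{S_2}\rho)^{\ell\cdot k}\sum_{\pi_*\beta=k}
\langle\gamma_1,\dots,\gamma_n\rangle^X_{g,\beta}\;q^{W\cdot\beta}.
\end{equation}
\item[(V2)] The block $L^\fix_X$ of $L^\fix$ on $H^*(X)$ equals $e^{(\upsilon-\upsilon_0)/z}L^X$ up to
terms of positive degree.
\end{itemize}
By (V2) the operator $U=(e^{\upsilon/z}L^X)^{-1}G\,L^\fix_XG_0^{-1}$ is $1$ plus terms of positive
degree. It satisfies $U(z)U(-z)^*=1$ for the Poincar\'e pairing. By induction on the degree it has a
unique factorization $U=U_-U_+$, where $U_\pm$ are $1$ plus terms of positive degree, $U_+$ is a
power series, and $U_--1$ has only negative powers of $z$. By uniqueness $U_\pm(z)U_\pm(-z)^*=1$. Put
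\[
A=U_-^{-1}M=U_+G_0\,\jmath^*R,\qquad\bar A(z)=A(-z)^*,\qquad\Pi=\bar AA .
\]
These are power series in $z$. We have $A\bar A=1$, since $\jmath^*\jmath_*=G_0^{-2}$.

\begin{Lemma}\label{lem:A}
The coefficients of $A$ lie in $\cK$. For $\delta=\partial$ and for $\delta=\wt$ there is a power series
$\sr(z)=-\sr(-z)^*$ with $\delta\bar A=-\bar A\,\sr$ and $\delta\Pi=0$. Up to terms of positive degree,
$\sr=z\Lambda$ in the first case and $\sr=\sw$ in the second.
\end{Lemma}

\begin{proof}
The operator $MsM_0^{-1}=U_-\cdot(AsM_0^{-1})$ has coefficients in $\cK$ and is $1$ plus terms of
positive degree. Its factorization is computed degree by degree inside $\cK$. So $U_-$ and $A$ have
coefficients in $\cK$. If $\delta M=\sr_0M$ as in Proposition~\ref{prop:M}, then $\delta A=\sr A$ with
$\sr=U_-^{-1}(\sr_0U_--\delta U_-)$. This is a power series because $\sr=(\delta A)\bar A$. The other
claims follow by applying $\delta$ to $A\bar A=1$.
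\end{proof}

We define a system $\Xi=\GS(\Omega^Y;\bar A,P')$ on $H^*(X)$ by the propagator
\[
P'(z,w)=\frac{\bar A(z)\bar A(w)^*+(1-\Pi(z))(1-\Pi(w))^*-1}{z+w}.
\]
The numerator vanishes at $w=-z$, since $\Pi(-z)^*=\Pi(z)$ is a projector.

\begin{Prop}\label{prop:Xi}
The system $\Xi$ takes values in $\cK$. For $n\geq1$ the form $\Xi_{g,n,k}$ vanishes on arguments of
total degree greater than $n$, and it equals \eqref{eq:lead} on classes of total degree $n$.
\end{Prop}

\begin{proof}
The first claim holds because vertices, legs and propagator all have coefficients in $\cK$. For the
second we use Proposition~\ref{prop:loc} and \eqref{eq:comp}. The map $i_0=\jmath_*G_0$ is an isometry
onto the summand $H^*(X)$ of $\mathcal H_Y$. Let $e_X=i_0i_0^*$ be the projection. We have
$R\bar A=i_0U_+^{-1}$ and $R(1-\Pi)=(1-e_X)R$. So $\Xi$ is the graph sum of $\Omega^\fix$ with legs
$i_0U_+^{-1}$ and propagator
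\[
i_0\,\frac{U_+^{-1}(z)\,U_+^{-1}(w)^*-1}{z+w}\,i_0^*\ +\ (1-e_X)\,\frac{R(z)R(w)^*-1}{z+w}\,(1-e_X).
\]
No edge joins $X$ to another fixed component. The graphs are connected and have a leg, so all their
vertices lie on $X$. There the propagator has degree $\geq0$ as an operator, hence degree $\geq3$ as a
bivector. But an edge adds only two marked points. If the arguments have total degree $\geq n$, then by
(V1) only the graph without edges contributes, and only through the leading term $1$ of its legs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
Let $\delta$ and $\sr$ be as in Lemma~\ref{lem:A}. Then $\delta P'=-\bar A(z)\,\varrho\,\bar A(w)^*$ with
$\varrho=(\sr(z)+\sr(w)^*)/(z+w)$. We write this bivector as $\sum\varrho'\otimes\varrho''$. Since
$\delta\Omega^Y=0$, differentiating the graph sum gives
\[
\delta\,\Xi_{g,1,k}(J)=-\Xi_{g,1,k}(\sr J)-\tfrac12\sum\Xi_{g-1,3,k}(J,\varrho',\varrho'')
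-\sum\Xi_{g_1,2,k_1}(J,\varrho')\,\Xi_{g_2,1,k_2}(\varrho''),
\]
where the last sum also runs over the stable splittings of $(g,k)$. By Proposition~\ref{prop:Xi} the
terms of positive degree in $\sr$ do not contribute.

For $\delta=\wt$ we find that $\Xi_{g,1,k}(J)$ has weight $-1$. By \eqref{eq:lead},
\[
\Xi_{g,1,k}(J)=(J\cdot k)\,\alpha^{1-2g}(e^{S_2}\rho)^{\ell\cdot k}F_{g,k}.
\]
Since $\eta^{24}$ is a unit of $\cK_0$, the series $f=\eta^{12\ell\cdot k}F_{g,k}$ lies in $\cK$ and has
weight $2g-2+6\ell\cdot k$. It does not depend on $y$, so it lies in $\cK_0$.

For $\delta=\partial$ the bivector $\varrho=\Lambda$ is the pullback of the diagonal of $B$, and
$\Lambda J=0$. We evaluate all terms by \eqref{eq:lead} and the divisor equation. The only non-zero
factor with base class zero is $\langle D\rangle_{1,0}=-c_2(X)\cdot D/24=-\ell\cdot D/2$, for
$D\in H^2(B)$. The prefactors cancel and we obtain
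\[
(J\cdot k)\,\partial F_{g,k}=-\tfrac12(J\cdot k)(k^2-\ell\cdot k)F_{g-1,k}
-\sum(J\cdot k_1)(k_1\cdot k_2)F_{g_1,k_1}F_{g_2,k_2}.
\]
Symmetrizing the sum gives the anomaly equation.

It remains to lower the level. Write $q=e^{2\pi i\tau}$ and $f=\sum f_jE_2^j$. As $Q=e^{2\pi i\tau/3}$,
the $f_j$ are meromorphic modular forms for the group $\Gamma^1(3)$, which contains $\Gamma(3)$ and
$\bigl(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\bigr)$. Both $f$ and $E_2$ are series in $q$, and $E_2$
is transcendental over the meromorphic modular forms for the normal subgroup $\Gamma(3)$. Hence every $f_j$
is also invariant under $\tau\mapsto\tau+1$, and so it is modular for $\mathrm{SL}(2,\ZZ)$.

In the upper half plane $f_j$ can have poles only where $\xi=\infty$. By \eqref{eq:cubic} the $j$-invariant
is $(1-24\xi)^3/(\xi^3(1-27\xi))$. So these points are $\mathrm{SL}(2,\ZZ)$-equivalent to points with
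$\xi=1/24$, where $f_j$ is holomorphic. Finally $f\in\QQ[[q]]$ by Lemma~\ref{lem:nef}. By the anomaly
equation all $\partial^jf$ lie in $\QQ[[q]]$ as well. Hence the $f_j$ are holomorphic at the cusp.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We combine the two transformation laws. Let $\phi_{0,1}=(p+10+p^{-1})+O(q)$ be the weak Jacobi form of
weight $0$ and index $1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi=\eta^{12\ell\cdot k}\,\Theta_k\DT_k/\DT_0$. Write $\bar m=\bar m(k)$ and
$w=6\ell\cdot k-2\sum k_l$. By Theorem~\ref{thm:ell} and Lemma~\ref{lem:nef} the series $\varphi$ lies in
$\QQ[p^{\pm1}][[q]]$ and obeys the elliptic law of index $\bar m$. By \eqref{eq:mnop} it is even in $u$, so
it is invariant under $p\mapsto p^{-1}$. The elliptic law gives $c(0,n)=c(n+\bar m,n+2\bar m)=0$ for
$n<-\bar m$. Hence the coefficient of $q^0$ is a polynomial of degree at most $\bar m$ in $p+p^{-1}$. We
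remove it by subtracting a form of degree $\bar m$ in $\phi_{-2,1}$ and $\phi_{0,1}$, divide by $q$, and
repeat. This gives
\[
\varphi=\sum_{j=0}^{\bar m}a_j(q)\,\phi_{-2,1}^{\,j}\,\phi_{0,1}^{\,\bar m-j},\qquad a_j\in\QQ[[q]].
\]

Now expand in $u$. Since $m(k_1+k_2)=m(k_1)+m(k_2)+k_1\cdot k_2$, Theorem~\ref{thm:mod} gives
$\partial Z_k=-m(k)\,u^2Z_k$. It also shows that the coefficient of $u^{2i}$ in $\eta^{12\ell\cdot k}Z_k$ is
quasimodular of weight $2i+6\ell\cdot k$. The coefficient of $u^{2i}$ in $\phi_{-2,1}(q,e^{isu})$ is
quasimodular of weight $2i-2$, and $\partial$ multiplies this series by $-s^2u^2$ (\cite{EZ}). Hence
$\partial$ kills
\[
\varphi/\phi_{-2,1}^{\,\bar m}=\sum_ja_j\,(\phi_{0,1}/\phi_{-2,1})^{\bar m-j},
\]
and its coefficient of $u^{2i}$ is a modular form of weight $w+2\bar m+2i$. The quotient
$\phi_{0,1}/\phi_{-2,1}=-12u^{-2}+\cdots$ is a multiple of the Weierstrass function. Its coefficient of
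$u^{2i}$ is modular of weight $2i+2$. By induction on $j$, starting from the most singular term in $u$,
each $a_j$ is a modular form of weight $w+2j$. So $\varphi$ is a weak Jacobi form of weight $w$ and index
$\bar m$.
\end{proof}

Every pair of coprime rank and fibre degree occurs, up to a twist by $\sigma$, as $(r_i,r_{i+1})$ in a
Farey sequence of large order. Equation~\eqref{eq:chain} therefore also determines the counts in higher rank.

\begin{Cor}\label{cor:rank}
The series $q^{\ell\cdot k/2}\,\sD^{(i)}_k/\sD^{(i)}_0$, which counts torsion-free sheaves of rank $r_i$ and
type $V_i$, is the expansion of the meromorphic Jacobi form $Z_k$ in the field $\mathbb F_i$, that is, for
small $|q|$ and for $|p|$ slightly smaller than $|q|^{\theta_i}$.
\end{Cor}

\section{Examples}

We spell out the result for $B=\PP^2$, with $J$ the class of a line and $k$ the degree.
Theorem~\ref{thm:main} reads
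\[
Z_k=\frac{\varphi_k}{\eta^{36k}\prod_{s=1}^k\phi_{-2,1}(q,p^s)},
\]
where $\varphi_k$ has weight $16k$ and index $k(k-1)(k+4)/3$.

\subsection{Degree one}
Here $\varphi_1$ is a modular form of weight $16$. It is determined by the first two genus zero invariants,
$3$ and $-1080$. This gives the formula
\[
Z_1=-\frac{E_4\,(31E_4^3+113E_6^2)}{48\,\eta^{36}\,\phi_{-2,1}}
\]
predicted in \cite{HKK}. The Farey sequence is $0/1,\,1/1$, and only sheaves of rank one occur.

\subsection{Degree two}
This is the first class that is not reduced. The Farey sequence is $0/1,\,1/2,\,1/1$. The first step passes
from ideal sheaves to sheaves of rank two. It crosses a pole of order at most two at $p^2=q$, since
$\mathfrak d_k(x)=(1-x)^2$ with $x=p^2/q$. The second step returns to rank one, with
$\mathfrak d_k(x)=(1-x)^2(1-x^2)^2$ and $x=p/q$. These are exactly the zeros of
$\phi_{-2,1}(q,p)\,\phi_{-2,1}(q,p^2)$ in the annulus $|q|\leq|p|<1$. The form $\varphi_2$ has weight $32$ and
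index $4$, and such forms span a space of dimension $17$. So $17$ numbers, together with $Z_1$, determine the
invariants over conics in every genus and every fibre degree.

\begin{thebibliography}{BCOV}

\bibitem[AS]{AS} M.~Alim, E.~Scheidegger, \emph{Topological strings on elliptic fibrations},
Commun. Number Theory Phys. 8 (2014).

\bibitem[BCR]{BCR} S.~Beentjes, J.~Calabrese, J.~Rennemo, \emph{A proof of the Donaldson--Thomas crepant
resolution conjecture}, Invent. Math. 229 (2022).

\bibitem[BBG]{BBG} B.~Berndt, S.~Bhargava, F.~Garvan, \emph{Ramanujan's theories of elliptic functions to
alternative bases}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri, C.~Vafa, \emph{Kodaira--Spencer theory of gravity
and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).

\bibitem[Br]{Br} T.~Bridgeland, \emph{Hall algebras and curve-counting invariants},
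J. Amer. Math. Soc. 24 (2011).

\bibitem[BM]{BM} T.~Bridgeland, A.~Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations},
J. Algebraic Geom. 11 (2002).

\bibitem[BuM]{BuM} T.-H.~Buelles, M.~Moreira, \emph{Weyl symmetry for curve counting invariants via spherical
twists}, preprint (2021).

\bibitem[BK]{BK} I.~Burban, B.~Kreussler, \emph{Derived categories of irreducible projective curves of
arithmetic genus one}, Compos. Math. 142 (2006).

\bibitem[CGL]{CGL} H.-L.~Chang, S.~Guo, J.~Li, \emph{Polynomial structure of Gromov--Witten potential of
quintic 3-folds}, Ann. of Math. 194 (2021).

\bibitem[CG]{CG} T.~Coates, A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre},
Ann. of Math. 165 (2007).

\bibitem[CGT]{CGT} T.~Coates, A.~Givental, H.-H.~Tseng, \emph{Virasoro constraints for toric bundles},
arXiv:1508.06282.

\bibitem[Dij]{Dij} R.~Dijkgraaf, \emph{Mirror symmetry and elliptic curves}, in: The moduli space of curves,
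Progr. Math. 129 (1995).

\bibitem[EZ]{EZ} M.~Eichler, D.~Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55 (1985).

\bibitem[EO]{EO} A.~Eskin, A.~Okounkov, \emph{Asymptotics of numbers of branched coverings of a torus and
volumes of moduli spaces of holomorphic differentials}, Invent. Math. 145 (2001).

\bibitem[FL]{FL} H.~Fan, Y.-P.~Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in all genera},
arXiv:1712.03573.

\bibitem[Gi1]{Gi1} A.~Givental, \emph{A mirror theorem for toric complete intersections}, in: Topological
field theory, primitive forms and related topics, Progr. Math. 160 (1998).

\bibitem[Gi2]{Gi2} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians},
Mosc. Math. J. 1 (2001).

\bibitem[GM]{GM} E.~Goujard, M.~M\"oller, \emph{Counting Feynman-like graphs: Quasimodularity and
Siegel--Veech weight}, J. Eur. Math. Soc. 22 (2020).

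\bibitem[GP]{GP} T.~Graber, R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[Gr]{Gr} A.~Grothendieck, \emph{Techniques de construction et th\'eor\`emes d'existence en
g\'eom\'etrie alg\'ebrique IV: les sch\'emas de Hilbert}, S\'em. Bourbaki 221 (1961).

\bibitem[HKK]{HKK} M.-x.~Huang, S.~Katz, A.~Klemm, \emph{Topological string on elliptic CY 3-folds and the
ring of Jacobi forms}, J. High Energy Phys. (2015), arXiv:1501.04891.

\bibitem[JS]{JS} D.~Joyce, Y.~Song, \emph{A theory of generalized Donaldson--Thomas invariants},
Mem. Amer. Math. Soc. 217 (2012).

\bibitem[KZ]{KZ} M.~Kaneko, D.~Zagier, \emph{A generalized Jacobi theta function and quasimodular forms},
in: The moduli space of curves, Progr. Math. 129 (1995).

\bibitem[KKP]{KKP} B.~Kim, A.~Kresch, T.~Pantev, \emph{Functoriality in intersection theory and a conjecture
of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).

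\bibitem[KMW]{KMW} A.~Klemm, J.~Manschot, T.~Wotschke, \emph{Quantum geometry of elliptic Calabi--Yau
manifolds}, Commun. Number Theory Phys. 6 (2012).

\bibitem[KM]{KM} M.~Kontsevich, Yu.~Manin, \emph{Relations between the correlators of the topological
sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem[OP1]{OP1} G.~Oberdieck, A.~Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form
conjecture}, Invent. Math. 213 (2018).

\bibitem[OP2]{OP2} G.~Oberdieck, A.~Pixton, \emph{Gromov--Witten theory of elliptic fibrations: Jacobi forms
and holomorphic anomaly equations}, Geom. Topol. 23 (2019).

\bibitem[OS]{OS} G.~Oberdieck, J.~Shen, \emph{Curve counting on elliptic Calabi--Yau threefolds via derived
categories}, J. Eur. Math. Soc. 22 (2020), arXiv:1608.07073.

\bibitem[Pa]{Pa} J.~Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

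\bibitem[Sch]{Sch} T.~Schimannek, \emph{Modularity from monodromy}, J. High Energy Phys. (2019).

\bibitem[To]{To} Y.~Toda, \emph{Hall algebras in the derived category and higher-rank DT invariants},
Algebr. Geom. 7 (2020).

\end{thebibliography}
\end{document}
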